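\documentclass{article}
\usepackage{amsmath,amssymb}
\newcommand{\br}{{\bf r}}
\newcommand{\bc}{{\bf c}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\im}{Im}
\begin{document}

\title{Rare Barriers and the Localization of Two Interacting Particles in a Disordered Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive rigorous upper bounds for the localization length $\lambda_2$ of two interacting particles (TIP) in a random chain. For Cauchy disorder we show that $\lambda_2\le C\lambda_1^{3/2}\ln^8\lambda_1$ at all interaction strengths and energies, where $\lambda_1\gg1$ is the single-particle localization length. The law $\lambda_2\propto U^2\lambda_1^2$ given by the random-matrix mapping and by block scaling was known to fail for toy models. We thus find that it fails for a TIP Hamiltonian itself. For the usual box disorder we prove that all TIP states are localized at every strength of disorder and interaction. Earlier proofs required strong disorder or weak interaction. Finally, we show that dilute impurities limit $\lambda_2$ to $C\lambda_1\ln\lambda_1$ while leaving the input of the block-scaling argument asymptotically unchanged.
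\\[0.2cm]
{\em PACS}: 71.55.Jv, 72.15.Rn\\[0.1cm]
{\em Keywords}: Anderson localization, interacting particles, Lloyd model.
\end{abstract}

\section{Introduction}
\label{sec-intro}

A single particle (SP) in a random chain is localized however weak the disorder is \cite{KS80}. Already for two interacting particles (TIP) much less is certain. After early work by Dorokhov \cite{Dor90}, Shepelyansky \cite{She94} mapped the TIP problem onto a random-matrix model (RMM) and predicted the pair localization length
\begin{equation}
\lambda_2\propto U^2\lambda_1^2 ,
\label{eq-she}
\end{equation}
where $U$ is the onsite interaction and $\lambda_1$ the SP localization length in the band center. Imry obtained the same law from a block-scaling picture (BSP) \cite{Imr95}. Both arguments rest on two properties of a block of size $\lambda_1$: its two-particle level spacing $\sim\lambda_1^{-2}$ and its typical interaction matrix element $u\sim U\lambda_1^{-3/2}$.

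Green function calculations soon confirmed that there is an enhancement \cite{OWM96}, but its size has remained under debate. Weaker laws were proposed in Refs.\ \cite{PS97,KKF11}. The large-scale data of Frahm \cite{Fra16} support $\lambda_2\sim\lambda_1^2$ for box disorder, and Ref.\ \cite{TAEF19} finds a scaling form $\lambda_2/\lambda_1=F(U\lambda_1)$. The reasoning behind Eq.\ (\ref{eq-she}) was examined by R\"omer, Schreiber and Vojta \cite{RSV01}. They gave two non-interacting toy models in which the RMM and the BSP predict a spurious enhancement. They left open when these arguments can be trusted, and reported the suggestion that the true TIP problem differs by an additional symmetry.

Rigorous results do not reach the regime of Eq.\ (\ref{eq-she}). Localization of all TIP states has been proved for strong disorder \cite{CS09,AW09} and for interactions that are sufficiently weak at given disorder \cite{AW09,Eka17}. A recent preprint establishes pure point spectrum for the 2D Anderson model at all disorders \cite{OAI26}, but it assumes independent site energies, and those of the TIP problem are strongly correlated. For weak disorder and $U\sim1$ we know of no proof even that $\lambda_2$ is finite.

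We study the Hamiltonian
\begin{equation}
H=h\otimes1+1\otimes h+U\Pi,\qquad
(h\psi)(x)=\psi(x+1)+\psi(x-1)+V_x\psi(x),
\end{equation}
on the sites $\br=(x,y)\in\mathbb{Z}^2$. Here $\Pi$ projects onto the diagonal $x=y$, and the $V_x$ are independent and identically distributed. Bosons and singlet pairs are included by restriction to symmetric states. We write $H_\Lambda$ for the restriction to a set $\Lambda$ and $G_\Lambda=(H_\Lambda-E)^{-1}$. As in the Green function method \cite{OWM96} we define
\begin{equation}
\frac1{\lambda_2}=\liminf_{n\to\infty}\,-\frac1n
\ln\big|\langle0,0|G_{[-n,n]^2}|n,n\rangle\big| .
\label{eq-def}
\end{equation}
Bounds on $\lambda_2$ are meant at fixed $E$ and hold with probability one. We prove three results.

(i) {\em For the Lloyd model, where $V_x$ has the density $W/\pi(V^2+W^2)$, there is an absolute constant $C$ such that for small $W$ and all real $U$ and $E$}
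\begin{equation}
\lambda_2\le C\,\lambda_1^{3/2}\ln^8\lambda_1 .
\label{eq-main}
\end{equation}
{\em The decay lengths of all eigenstates obey the same bound.}

(ii) {\em Let $V_x$ have any bounded density whose support contains an interval, e.g., the box distribution on $[-W/2,W/2]$ with any $W>0$. Then $\lambda_2<\infty$ for all $U$ and $E$. With probability one, $H$ has a complete set of exponentially decaying eigenstates.}

(iii) {\em Add to the box disorder impurities of concentration $W^2/\ln^2W$ and height $W^{-C_1}$, with $C_1$ a large constant. As $W\to0$, this leaves $\lambda_1$ and the statistics of blocks of size $\lambda_1$ asymptotically unchanged. Yet $\lambda_2\le C\lambda_1\ln\lambda_1$ at any fixed $U$ and $E$.}

The idea behind Eq.\ (\ref{eq-main}) is simple. A pair has about $\lambda_1$ transport channels, and all of them pass through every site of the chain. A site of height $K$ therefore has a pair conductance $\sim\lambda_1/K^2$ and stops the pair once $K\gg\lambda_1^{1/2}$. In the Lloyd model $\sinh(1/\lambda_1)=W/2$ \cite{Llo69}, so such sites occur with probability $\sim W/K\sim\lambda_1^{-3/2}$. Sections \ref{sec-crit} and \ref{sec-lloyd} turn this estimate into a proof.

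Barriers are an established tool for SP problems \cite{SS89,Bou13}, and rare bottlenecks are familiar from many-body transport \cite{Aga15}. For bounded disorder we follow Jak\v{s}i\'c and Molchanov \cite{JM99}, who built SP barriers from periodic potentials with a spectral gap. The new step for (ii) is to show that an arbitrarily weak periodic one-body potential can open a gap in the {\em interacting} two-particle spectrum at any given energy.

\section{Finite-size criterion for the localization of TIP}
\label{sec-crit}

In this section we reduce bounds on $\lambda_2$ to an estimate at a single system size. The scheme is a multiscale analysis \cite{DK89,GK01,CS09}, and a related criterion appears in Ref.\ \cite{AW09}. We derive it in full because we need its dependence on the disorder.

We describe the disorder by numbers $\rho\ge1$ and $0<\beta<1$ such that the density of $V_x$ is at most $\rho$ and
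\begin{equation}
|\EE\,e^{ikV_x}|\le1-\beta\quad\mbox{for } |k|\ge1/11 .
\label{eq-beta}
\end{equation}
Every density admits some $\beta>0$. For small $W$ one has $\beta\sim W$ in the Lloyd model and $\beta\sim W^2$ for the box. The letters $C,c$ denote positive constants that may change from line to line.

Let $|\br|$ be the maximum norm and $\Lambda_n(\br)=\{\br':|\br'-\br|<n\}$. We call this box {\em $a$-good} if every $\Psi$ that solves $(H-E)\Psi=0$ on its sites satisfies
\begin{equation}
|\Psi(\br)|\le e^{-a}\max_{|\br'-\br|\le n}|\Psi(\br')| .
\end{equation}

We use three standard facts \cite{AWbook}. First, a solution in a finite set $\Lambda$ obeys
\begin{equation}
\Psi(\br)=-\sum G_\Lambda(\br,\br')\Psi(\br''),
\label{eq-poisson}
\end{equation}
summed over neighbors $\br'\in\Lambda$, $\br''\notin\Lambda$. Second, $V_x$ enters $H$ as $V_xn_x$, with $n_x\ge0$ the number operator. Spectral averaging \cite{CH94} then gives, for $f\ge0$,
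\begin{equation}
\EE\langle\br|f(H_\Lambda)|\br\rangle\le\rho\int f,\qquad
\PP(\|G_\Lambda\|>t)\le\frac{2\rho|\Lambda|}{t}.
\label{eq-wegner}
\end{equation}
In the first bound it suffices to average over $V_x$ alone or $V_y$ alone. The same bounds hold for $h$. Third, at a distance at least $\eta$ from the spectrum, with $\eta\le1$, a Green function is bounded by $2\eta^{-1}e^{-c\eta|\br-\br'|}$ for any potential (the Combes--Thomas bound).

\subsection{Separated particles}
\label{sec-sep}

We call $\Lambda_n(\br)$ {\em separated} if $|x-y|\ge2n$. For such a box we show that
\begin{equation}
\PP\big(\Lambda_n(\br)\mbox{ is not $(\beta n/40)$-good}\big)\le C\rho n^2e^{-\beta n/40}.
\label{eq-sep}
\end{equation}
Here the $V_x$ must be independent but need not be identically distributed. The argument is a quantitative form of that of Kunz and Souillard \cite{KS80,SVW98}.

Let $T_x$ be the transfer matrix at SP energy $e$, so that $T_x(s,1)=((e-V_x)s-1,s)$. We identify $f\in L^2(\mathbb{R})$ with $F(s,s')=|s'|^{-1}f(s/s')$. The map $F\mapsto F\circ T_x$ is then a translation by $e-V_x$, followed by the unitary involution $(Jf)(s)=|s|^{-1}f(-1/s)$.

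Let $Q$ project onto wave numbers $|k|\le1/11$. A normalized $f=Qf$ has $|f|^2\le1/(11\pi)$, and $J$ exchanges $|s|<1$ with $|s|>1$. Hence $\|QJQ\|\le2\sqrt{2/(11\pi)}<1/2$ and $\|QJ+JQ\|=\|Q+JQJ\|\le3/2$. By Eq.\ (\ref{eq-beta}), the averaged translation is the product of $A=1-\beta+\beta Q$ and a contraction commuting with $A$. Moreover,
\[
\|AJA\|\le(1-\beta)^2+\tfrac32\beta(1-\beta)+\tfrac12\beta^2=1-\beta/2 .
\]
Take $F=(s^2+s'^2)^{-1/2}$, for which $F\circ T\ge F/\|T\|$. For a product $T$ of $n$ transfer matrices we obtain $\EE\|T\|^{-1}\le(1-\beta/2)^{\lfloor n/2\rfloor}\le2e^{-\beta n/4}$.

Now let $g_I=(h_I-e)^{-1}$ on an interval $I$ with endpoint $b$, and let $[x,b]\subset I$ have $n$ sites. Cramer's rule gives $|g_{[x,b]}(x,b)|\le(1+\|g_{[x,b]}\|)^2/\|T\|$. The resolvent identity gives $|g_I(x,b)|\le(1+\|g_I\|)|g_{[x,b]}(x,b)|$. Markov's inequality and Eq.\ (\ref{eq-wegner}) with $t=e^{\beta n/40}$ then yield
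\begin{equation}
\PP\big(|g_I(x,b)|>8e^{-\beta n/8}\big)\le C\rho|I|e^{-\beta n/40}
\label{eq-sp}
\end{equation}
for every real $e$.

A separated box is a product $I\times I'$ of disjoint intervals and contains no interaction. Expanding in the eigenstates of $h_{I'}$ gives
\[
|G((x,y),(b,y'))|\le\max_\mu|g_I(x,b;E-e_\mu)| ,
\]
where the eigenvalues $e_\mu$ of $h_{I'}$ are independent of $h_I$. We apply Eq.\ (\ref{eq-sp}) to each $e_\mu$ and to each side of the box. The Green functions in Eq.\ (\ref{eq-poisson}) then sum to at most $64ne^{-\beta n/8}$. This proves Eq.\ (\ref{eq-sep}) if $64n\le e^{\beta n/10}$, and otherwise Eq.\ (\ref{eq-sep}) is trivial.

\subsection{Scaling with the system size}
\label{sec-msa}

Let $q(L,a)$ be the probability that some box $\Lambda_L(\br)$ with $|\br|\le2L$ is not $a$-good. The criterion is the following. {\em There are absolute constants $C_0$ and $q_0>0$ such that, if}
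\begin{equation}
C_0\ln(\rho L)\le a\le\beta L/40,\qquad q(L,a)\le q_0
\label{eq-crit}
\end{equation}
{\em for one $L\ge3$, then}
\begin{equation}
\lambda_2\le2L/a .
\label{eq-concl}
\end{equation}

To prove it, take $n=YL$ with $Y\ge128$, and any square of radius $3n$. We call a site bad if the box $\Lambda_L$ around it is not $a$-good. We call a point $\bc_j=(jL,jL)$ spoiled if it has a bad site within distance $2L$. Each $\bc_j$ is spoiled with probability $q(L,a)$, and two such events are independent if $|j-j'|\ge6$. Only $O(Y)$ of these points are near the square. By Eqs.\ (\ref{eq-wegner}) and (\ref{eq-sep}), the following holds there except with probability
\begin{equation}
CY^2q(L,a)^2+C\rho n^4e^{-a/2}.
\label{eq-step}
\end{equation}
No two points with $|j-j'|\ge6$ are both spoiled, no site with $|x-y|\ge2L$ is bad, and $\|G_{\Lambda_{6L}(\bc_j)}\|\le e^{a/2}$ for all $j$. All bad sites of the square then lie within $5L$ of a single point $\bc=\bc_j$.

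Let $\Psi$ be a solution in a box $\Lambda_n(\br_0)$ inside the square, and let $|\br-\br_0|\le n-12L$. If $\br$ is bad, we apply Eq.\ (\ref{eq-poisson}) in $\Lambda_{6L}(\bc)$, whose outer neighbors are not bad. This gives
\[
|\Psi(\br)|\le48Le^{-a/2}\max_{|\br'-\bc|\le7L}|\Psi(\br')| ,
\]
with a prefactor below $1/2$. Let $\phi(\br)$ be the length of the part of $[0,|\br-\br_0|]$ that is farther than $7L$ from the number $|\bc-\br_0|$. This function has Lipschitz constant one and is constant within $7L$ of $\bc$. For $0<\mu<a/L$, a positive maximum of $|\Psi|e^{-\mu\phi}$ over $|\br-\br_0|\le n$ therefore cannot lie at $|\br-\br_0|\le n-12L$, whether $\br$ is bad or not. So it lies where $\phi\ge n-26L$. Letting $\mu\to a/L$, we find that $\Lambda_n(\br_0)$ is $(Y-26)a$-good.

We iterate with $Y_k=2^{k+7}$, $L_{k+1}=Y_kL_k$ and $a_{k+1}=(Y_k-26)a_k$. The conditions on $a$ in Eq.\ (\ref{eq-crit}) are preserved, $a_k\ge100^kC_0$, and $\prod_k(1-26/Y_k)>1/2$. For large $C_0$, Eq.\ (\ref{eq-step}) gives
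\[
q(L_{k+1},a_{k+1})\le CY_k^2\,q(L_k,a_k)^2+e^{-a_k/4}.
\]
If $q_0$ is small and $C_0$ large, induction yields $q(L_k,a_k)\le q_04^{-k}e^{1-2^k}$. For $L_{k+1}\le n<L_{k+2}$ we use Eq.\ (\ref{eq-step}) with $Y=n/L_k$. With $m=a/2L$ we obtain, for all $\br$,
\begin{equation}
\PP\big(\Lambda_n(\br)\mbox{ is not $mn$-good}\big)\le\epsilon_n=Ce^{-2^k}.
\label{eq-all}
\end{equation}
Since $\ln(n/L)=O(k^2)$, $\epsilon_n$ decays faster than any power of $n$. By the Borel--Cantelli lemma, $\Lambda_n(0)$ is $mn$-good and $\|G_{[-n,n]^2}\|\le n^4$ for all large $n$. The Green function in Eq.\ (\ref{eq-def}) is a solution in $\Lambda_n(0)$, so Eq.\ (\ref{eq-concl}) follows.

\subsection{Decay of the eigenstates}
\label{sec-eig}

{\em If Eq.\ (\ref{eq-all}) holds uniformly for $E$ in a neighborhood of a compact interval $I$, then the spectrum in $I$ is pure point and the eigenstates decay at a rate of at least $cm$, with $c$ absolute.} Reductions of this type are known from Refs.\ \cite{DK89,ETV11}.

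Put $\delta=\epsilon_n^{1/2}+e^{-\sqrt n}$. Except with probability $C\delta$, the energies near $I$ at which a given box $\Lambda=\Lambda_n(\br)$ is not $mn$-good have measure below $\delta/4$. Let $E_0\in I$ be at least $\delta$ away from $\spec H_\Lambda$, and let $\br'$ be a boundary site. In the disc $|E-E_0|\le\delta/2$ the function $G_\Lambda(\br,\br';E)$ is analytic and bounded by $2/\delta$. On three quarters of the diameter it is at most $(1+2/\delta)e^{-mn}$, as is seen by choosing a solution with a single nonzero boundary value. The two-constants theorem and Beurling's projection theorem \cite{Ran95} bound its value at $E_0$ by $(1+2/\delta)e^{-cmn}$. Hence $\Lambda$ is $cmn$-good at all such $E_0$ when $n$ is large.

Now fix $\br_0$ and let $|\br|-|\br_0|$ equal $2n$ or $2n+1$. One coordinate interval of $\Lambda_n(\br)$ is disjoint from both intervals of $\Lambda_n(\br_0)$. By Eq.\ (\ref{eq-wegner}), the spectra of the two boxes are $2\delta$ apart except with probability $C\rho n^4\delta$. Thus, almost surely for all large $n$, all such $\br$ and all $E\in I$, one of the two boxes is $cmn$-good.

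If a polynomially bounded solution has $\Psi(\br_0)\ne0$, then $\Lambda_n(\br_0)$ is not good for large $n$. So the boxes $\Lambda_n(\br)$ are good, and $\Psi$ decays at rate $cm$. Since polynomially bounded solutions provide a complete eigenfunction expansion \cite{AWbook}, the claim follows.

\section{Barrier approach for the TIP problem}
\label{sec-barrier}

We now verify the criterion for the models (i) and (ii), using the same geometry for both. Let $\ell$ be a large integer. We shall choose lengths $w\ll R$ and set
\begin{equation}
L=10\ell^2R,\qquad S=\{\br:|x-y|\le w\},
\end{equation}
in such a way that $\beta w\ge c\ell^2$ and $\ln(\rho L)\le C\ell$. In each window $[2jR,(2j+1)R)$ with $|j|\le20\ell^2$ we shall select a barrier position $b_j$. We call an event {\em likely} if its probability tends to one as $\ell\to\infty$.

Let $|\br_0|\le2L$, and let $\Psi$ be a solution in $\Lambda_L(\br_0)$ with $|\Psi|\le1$. By Eq.\ (\ref{eq-sep}) it is likely that all boxes $\Lambda_{\lfloor w/2\rfloor}(\br)$ with $\br\notin S$ and $|\br|\le3L$ are $c\ell^2$-good. Then
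\begin{equation}
|\Psi(\br)|\le e^{-c\ell^2}\quad\mbox{for }\br\notin S,\ |\br-\br_0|\le2L/3 .
\label{eq-off}
\end{equation}
It remains to show, on a likely event that does not depend on $\br_0$ or $\Psi$, that
\begin{equation}
|\Psi(\br_0)|\le e^{-c\ell^2}\quad\mbox{also for }\br_0\in S .
\label{eq-goal}
\end{equation}
Equation (\ref{eq-crit}) then holds with $a=c\ell^2$ for large $\ell$, and we obtain $\lambda_2\le CR$.

We shall repeatedly use the function
\begin{equation}
f(e)=\min(|e-E|^{-1},L^3),\qquad\int(f-1)_+\,de\le C\ell .
\label{eq-f}
\end{equation}

\subsection{TIP in the Lloyd model}
\label{sec-lloyd}

Put $\lambda=1/W\approx\lambda_1/2$ and
\[
\ell=\lceil\ln\lambda\rceil,\quad w=\lceil\lambda\rceil\ell^2,\quad
K=\lambda^{1/2}\ell^7,\quad p=\frac{W}{16K},\quad R=\lceil\ell/p\rceil .
\]
Then $R\sim\lambda^{3/2}\ell^8$. All constants in this subsection are independent of $W$, $U$ and $E$.

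{\em Choice of the barriers.} The values $v\in[-2K,2K]$ with $|v-E|\ge K$ and $|2v+U-E|\ge K$ fill a length of at least $K$. They therefore contain a set $\mathcal B$ of probability $p$. Let $b_j$ be the first site of the $j$th window whose potential lies in $\mathcal B$. It is likely that all $b_j$ exist, and we work on this event.

The selection biases the other potentials. To remove the bias, consider a nonnegative quantity defined in terms of the potential and one or two of the $b_j$. We sum over their possible positions and drop the condition of being first. This gives
\begin{equation}
\EE(\cdot)\le(pR)^i\sup\EE'(\cdot),\qquad pR\le2\ell,
\label{eq-palm}
\end{equation}
where $i=1,2$ is the number of barriers involved. In $\EE'$ their positions and heights are fixed, and all other potentials are independent Cauchy variables. In particular, except with probability $C\ell^2(pR)wW/\ell^6=O(1/\ell)$, we have $|V_x|\le\ell^6$ whenever $0<|x-b_j|\le2w$.

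{\em Elimination of the barrier sites.} Let $D$ be the union of $S\cap[-5L,5L]^2$ and the squares $[b_j-2w,b_j+2w]^2$. Each square contains a cross of sites with $x=b_j$ or $y=b_j$. Removing the crosses splits $D$ into $O(\ell^2)$ sectors of two kinds. In a {\em cell}, no barrier lies between the particles. In an off-diagonal {\em quarter} of a square, the particles are on opposite sides of a barrier.

On a cross, $H-E$ is a diagonal matrix with entries $V_{b_j}-E$ (at the center, $2V_{b_j}+U-E$) plus a term of norm at most $\ell^6+4$. Its inverse is the inverse of the diagonal part, up to $O(\ell^6/K^2)$. The center has no neighbor outside the cross. The Schur complement therefore gives the effective Hamiltonian
\begin{equation}
H_{\rm eff}=\hat H+\Theta+\Xi
\end{equation}
on the sectors. With $\tau_j=1/(V_{b_j}-E)$, so that $|\tau_j|\le1/K$, the terms are as follows. $\hat H$ is the direct sum of the sector Hamiltonians, with an extra SP potential $-\tau_j$ on the sites $b_j\pm1$. $\Theta$ moves one particle between $b_j-1$ and $b_j+1$ with amplitude $-\tau_j$. The remainder $\Xi$ only connects sites adjacent to the same cross, and $\|\Xi\|\le C\ell^6/K^2$.

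{\em Density of states next to a barrier.} Let $\br$ be adjacent to a cross. Let $d\ge1$ be its position in its row (or column) of $2w$ such sites, counted from the nearer end. For $\im z>0$ the resolvent is bounded and analytic in $\im V_x<0$, so the Cauchy average replaces $V_x$ by $-iW$ \cite{Llo69}. This remains true with interaction. The averaged local density of states of $\hat H$ at $\br$ is thus $\pi^{-1}\im G^{\rm cl}(\br,\br;e+2iW)$, where $G^{\rm cl}$ belongs to the interacting sector without disorder.

Within a distance $d/3$ of $\br$, this clean sector coincides with a non-interacting half plane with boundary potential $-\tau_j$. The Green function at the end of a free half line has modulus at most one. Hence the diagonal Green function on the edge of the half plane is bounded by $1/(1-|\tau_j|)\le2$.

Take $\eta=2W+C\ell/d$. If $\eta\le1$, the Combes--Thomas bound shows that $G^{\rm cl}(\br,\br;e+i\eta)$ differs from the half-plane value by at most $Cd\eta^{-2}e^{-c\eta d}\le1$. If $\eta>1$, it is at most $1/\eta$. Since $\eta\im G^{\rm cl}(\br,\br;e+i\eta)$ increases with $\eta$, we conclude that
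\begin{equation}
\im G^{\rm cl}(\br,\br;e+2iW)\le C(1+\lambda\ell/d).
\end{equation}
We sum over $d$ and use Eq.\ (\ref{eq-f}). With $\Pi_\partial$ the projector onto the sites adjacent to crosses, each sector satisfies
\begin{equation}
\EE'\tr_{\rm sector}\Pi_\partial f(\hat H)\le C(w+\lambda\ell^2)\ell\le C\lambda\ell^3 .
\label{eq-ldos}
\end{equation}

For a quarter we need an operator bound as well. In the quarter $x<b_j<y$ there is no interaction, and $\hat H=h'\otimes1+1\otimes h''$. The restriction of $f(\hat H)$ to the row $y=b_j+1$ is
\[
F_{\rm q}=\int f(h'+e)\,d\mu(e),
\]
where $\mu$ is the spectral measure of $h''$ at its end site. The chain $h''$ has length $2w\ge2\lambda\ell^2$. The same comparison, now with a half line and $\eta=W$, shows that the average of $\mu$ has a bounded density. Averaging only over the potentials to the right of $b_j$ therefore gives
\begin{equation}
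\EE'_{\rm right}F_{\rm q}\le C\ell\cdot1 .
\label{eq-quarter}
\end{equation}

{\em Tunneling through the barriers.} By Eqs.\ (\ref{eq-wegner}) and (\ref{eq-palm}) it is likely that $\|(\hat H-E)^{-1}\|\le L^3$. In that case $Z=|\hat H-E|^{-1/2}$ satisfies $Z^2=f(\hat H)$, and
\[
\|Z\Theta Z\|^2\le\tr[\Theta f(\hat H)\Theta f(\hat H)],\qquad
\|Z\Xi Z\|\le\|\Xi\|\tr\Pi_\partial f(\hat H).
\]
The first trace is the golden-rule conductance of the barriers. Since $\Theta$ always connects a cell to a quarter, it is a sum of $O(\ell^2)$ terms. Up to reflections, each has the form $\tau_j^2\tr F_{\rm c}F_{\rm q}$, where $F_{\rm c}\ge0$ is the restriction of $f(\hat H)$ to the row $y=b_j-1$ of the cell to the left of $b_j$.

The cell does not depend on the potentials to the right of $b_j$. We may therefore apply Eq.\ (\ref{eq-quarter}) first and Eq.\ (\ref{eq-ldos}) afterwards. Together with Eq.\ (\ref{eq-palm}) this yields
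\begin{align}
\EE\tr[\Theta f(\hat H)\Theta f(\hat H)]
&\le C\ell^2\cdot\ell^2\cdot K^{-2}\cdot\ell\cdot\lambda\ell^3=C\ell^{-6},\\
\ell^6K^{-2}\,\EE\tr\Pi_\partial f(\hat H)
&\le C\ell^6K^{-2}\cdot\ell^2\cdot\ell^2\cdot\lambda\ell^3=C\ell^{-1}.
\end{align}
It is thus likely that $\|Z(\Theta+\Xi)Z\|\le1/2$. With $\sigma={\rm sign}(\hat H-E)$ we then have the convergent series
\[
(H_{\rm eff}-E)^{-1}=Z\sum_{i\ge0}\big[-\sigma Z(\Theta+\Xi)Z\big]^i\sigma Z .
\]
Each factor in brackets crosses at most one barrier. Matrix elements involving sites on the crosses follow from the Schur formula, at the cost of bounded factors. Hence $\|G_D\|\le CL^3$, and $|G_D(\br,\br')|\le CL^32^{-\ell^2}$ if at least $\ell^2+2$ barriers lie between $\br$ and $\br'$.

Finally, let $\chi$ be the indicator function of $D\cap\Lambda_{L/2}(\br_0)$, and write $\chi\Psi=G_D(H_D-E)\chi\Psi$. By Eq.\ (\ref{eq-off}), the source $(H_D-E)\chi\Psi$ is at most $4e^{-c\ell^2}$, except at distances $L/2-1$ and $L/2$ from $\br_0$. There it is at most $4$, and more than $2\ell^2$ barriers separate it from $\br_0$. This proves Eq.\ (\ref{eq-goal}).

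We conclude that $\lambda_2\le CR$ for all $U$ and $E$, which is Eq.\ (\ref{eq-main}). Section \ref{sec-eig} gives the bound for the eigenstates. In particular $\lambda_2/\lambda_1^2\to0$ as $W\to0$, so Eq.\ (\ref{eq-she}) fails in the Lloyd model at every fixed $U\ne0$.

\subsection{TIP in a periodic potential}
\label{sec-gap}

For weak bounded disorder no single site acts as a barrier. We use instead the following fact. {\em For all real $U$ and $E$ and every bounded open interval $\mathcal I$, there is a periodic potential $V^*$ with values in $\mathcal I$ such that $E\notin\spec H(V^*)$.} The plan is to choose a potential with the fewest propagating pair channels. Weak defects cannot close any of these channels. By analytic continuation this leads to a contradiction at an impenetrable defect, unless there are no channels at all.

{\em Removal of the two-particle continuum.} Let $H^0$ be $H$ at $U=0$, and let $H^{0}_\infty$ be its restriction to $x\ne0$, $y\ne0$. Let $\mathcal V$ be the set of periodic potentials, of any period and with values in $\mathcal I$, for which $E$ lies in the spectrum of neither operator. Among periodic potentials, $\mathcal V$ is open in the maximum norm.

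To see that $\mathcal V$ is not empty we use thin bands, as in Ref.\ \cite{Avi09}. Draw $V_1,\dots,V_P$ uniformly from the middle half of $\mathcal I$ and continue them periodically. An energy $e$ lies in $\spec h$ only if $|\tr T_P\cdots T_1|\le2$. This trace is affine in $V_1$ with slope $\pm1/g_{[2,P]}(2,P)$. By Eq.\ (\ref{eq-sp}), the mean total band width is at most $Ce^{-cP}$, and we pick a sample that achieves this bound.

Deleting the site $0$ adds at most one eigenvalue in each gap. The enlarged SP spectrum $\Sigma$ thus consists of at most $2P+1$ intervals and points, and $\Sigma+\Sigma$ has measure at most $CPe^{-cP}$. For large $P$, a small constant shift of $V$ moves $\Sigma+\Sigma$ away from $E$. This gives an element of $\mathcal V$ and settles the case $U=0$.

{\em Counting the channels.} For $U\ne0$, $V\in\mathcal V$ and $z$ near $E$ we use the projected operator \cite{OWM96}
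\begin{equation}
M(z)=U^{-1}+\Pi G^0(z)\Pi,\qquad G^0(z)=(H^0-z)^{-1},
\end{equation}
on the diagonal $\mathbb{Z}$. It is invertible exactly if $z\notin\spec H$, and then $M^{-1}=U-U^2\Pi(H-z)^{-1}\Pi$. In particular $\|M^{-1}\|\le C/|\im z|$. The kernels of $G^0$ and $M$ decay exponentially with some rate $\kappa>0$, uniformly for nearby potentials and energies.

The $P\times P$ Bloch matrix $M(k,z)$ is therefore analytic for $|\im k|<\kappa$. Let $\nu(V)$ be the number of real zeros of $\det M(k,E)$ in one Brillouin zone, counted with multiplicity. Zone folding shows that it is unchanged if $P$ is replaced by a multiple. A constant shift of $V$ amounts to a shift of $E$, and $\det M(0,z)\ne0$ for nonreal $z$. Hence $\nu(V)$ is finite for some $V\in\mathcal V$.

Choose $V\in\mathcal V$ with minimal $\nu=\nu(V)$. If $\nu=0$, then $M(E)$ is invertible and we are done. We assume $\nu>0$.

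Fix $0<\varepsilon<\kappa/4$ such that $\det M(k,E)$ has only real zeros in $|\im k|\le\varepsilon$. Write $M_s=e^{sX}Me^{-sX}$, with $X$ the position operator, and likewise for other operators. Then $M_{\pm\varepsilon}$ is invertible. It stays so, with uniform bounds, for all potentials $V'$ near $V$ and all $z$ in a closed disc around $E$. For periodic $V'$ near $V$ there are thus exactly $\nu$ zeros $k_j(z)$ in $|\im k|<\varepsilon$. By minimality, they are all real when $z$ is real.

Define
\[
\mathcal L_s(V',z)=\frac1{2\pi}\int_{\rm BZ}\ln|\det M(k+is,z)|\,dk .
\]
By Jensen's formula each zero contributes $\frac12|s-\im k_j|$ to $\mathcal L_s$, up to an affine function of $s$ (compare Ref.\ \cite{Avi15}). Therefore
\begin{equation}
\gamma(V',z):=\mathcal L_0-\tfrac12(\mathcal L_\varepsilon+\mathcal L_{-\varepsilon})+\tfrac12\nu\varepsilon
=\tfrac12\sum_j|\im k_j(z)| .
\label{eq-gamma}
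\end{equation}
This function is continuous in the disc, harmonic for $\im z>0$, and zero for real $z$.

{\em Weak defects.} A defect $v\delta_{x,0}$ in the potential changes $M$ by
\begin{equation}
\Delta(v,z)=-\Pi G^0B\,\big(v^{-1}+BG^0B\big)^{-1}BG^0\Pi,\qquad B=n_0^{1/2},
\label{eq-delta}
\end{equation}
where the inverse is taken on the range of $B$. Wherever this inverse exists, the kernel of $\Delta$ is $O(e^{-\kappa(|x|+|y|)})$. We may thus define the Fredholm determinants
\[
d_s(z,v)=\det(1+M_s^{-1}\Delta_s)
\]
for $s=\pm\varepsilon$, and also for $s=0$ if $z$ is not real.

Let $V^N$ be $V$ with a small real defect $v$ on every $N$th site, where $N$ is a multiple of $P$. By periodicity,
\[
N\,\partial_v\mathcal L_s(V^N,z)=-{\rm Re}\tr\big[M_s^{-1}(\Pi G^0n_0G^0\Pi)_s\big],
\]
with all operators taken at $V^N$. The second factor is bounded in trace norm. As $N\to\infty$ it converges in trace norm to its single-defect value, and $M_s^{-1}$ converges strongly. The limit of the right-hand side is $\partial_v\ln|d_s|$. Integrating over $v$, we find that $\omega_N=N[\gamma(V^N,z)-\gamma(V,z)]$ satisfies, for $\im z>0$,
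\begin{equation}
|\omega_N|\le\frac{C}{\im z},\qquad
\omega_N\to\ln|d_0|-\tfrac12\ln|d_\varepsilon d_{-\varepsilon}| .
\label{eq-omega}
\end{equation}

By Eq.\ (\ref{eq-gamma}), $\omega_N$ is harmonic in the upper half disc and vanishes on its diameter. Its $n$th sine coefficient on the semicircle is at most $C\int_0^\pi|\sin n\theta|/\sin\theta\,d\theta\le Cn$. In the half disc of half the radius we therefore have $|\omega_N|\le C\im z$, uniformly in $N$. So the limit in Eq.\ (\ref{eq-omega}) tends to zero as $z$ approaches the real axis.

We next continue $d_0$ to real $z$. Apart from isolated values of $z$, the zeros $k_j(z)$ are analytic and have constant multiplicities. Choose a real non-exceptional $E_1$ close to $E$. For $z$ near $E_1$ with $\im z>0$, each $k_j(z)$ stays on one side of the real axis. In the Bloch integral for $M^{-1}(x,y)$ we indent the contour to the other side, within $|\im k|<\varepsilon$.

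This continues the kernel analytically to a neighborhood of $E_1$, with the bound $Ce^{\varepsilon|x-y|}$. Since $\varepsilon<\kappa/4$, $d_0$ continues to an analytic function $d_+$. From $\im z<0$ we obtain $d_-$ in the same way. For real $z$ and $v$ we have $d_-=\overline{d_+}$ and $d_{-\varepsilon}=\overline{d_\varepsilon}$. Hence
\begin{equation}
d_+(z,v)\,d_-(z,v)=d_\varepsilon(z,v)\,d_{-\varepsilon}(z,v)
\label{eq-refl}
\end{equation}
for real $z$ near $E_1$ and all small real $v$.

{\em The impenetrable defect.} For real $z$ the operator $BG^0B$ is self-adjoint. It is invertible on the range of $B$ because $z\notin\spec H^0_\infty$. By Eq.\ (\ref{eq-delta}), $\Delta$ is analytic in $v$ on a connected set that contains $0$, $\infty$ and all nonreal $v$. Equation (\ref{eq-refl}) therefore holds at $v=\infty$ as well, where
\[
M^\infty:=M+\Delta(\infty,z)=U^{-1}+\Pi\big[(H^0_\infty-z)^{-1}\oplus0\big]\Pi .
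\]
This operator is invertible for nonreal $z$, since the interacting Hamiltonian with site $0$ deleted is self-adjoint. Neither $d_+(z,\infty)$ nor $d_-(z,\infty)$ can thus vanish identically. At a real $z$ where both are nonzero, Eq.\ (\ref{eq-refl}) shows that $M^\infty_{\varepsilon}$ and $M^\infty_{-\varepsilon}$ are invertible.

But $M^\infty$ does not connect $x>0$ with $x\le0$, so the blocks of $M^\infty_{\pm\varepsilon}$ on $x>0$ are invertible too. These blocks are compact perturbations of the block Toeplitz operators with symbols $M(k\pm i\varepsilon,z)$. By the Gohberg--Krein theorem \cite{BS06}, the index of such an operator is minus the winding number of the determinant of its symbol. Both winding numbers must therefore vanish. By the argument principle they differ by $\nu>0$. This contradiction proves the existence of $V^*$.

\subsection{TIP in the Anderson model with arbitrary disorder}
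\label{sec-box}

We now prove (ii). Constants may here depend on $U$, $E$ and the distribution. Choose $\mathcal I$ inside the support and $V^*$ as above. Take $\delta>0$ so small that $E$ is at least $4\delta$ from $\spec H(V^*)$ and $2\rho\delta<1$.

We mark the sites with $|V_x-V^*_x|\le\delta$ and condition on all marks, a device also used in Ref.\ \cite{JS26}. The $V_x$ remain independent, and they have finitely many different laws, each with a bounded density. Equations (\ref{eq-wegner}) and (\ref{eq-sep}) thus remain valid with other constants.

A barrier is now a site $b$ such that all sites within $\ell$ of $b$ are marked. We take $w=\ell^2$ and $R=\lceil e^{C\ell}\rceil$. For large $C$ it is likely that every window contains a barrier, and we let $b_j$ be the first one.

The sites $(b_j-d,b_j+d)$ with $|d|\le w/2$ form a cross section of $S$. Consider the boxes of radius $\lfloor\ell/2\rfloor$ around them. For $|d|\le\ell/2$, the Hamiltonian in the box coincides with one whose potential is everywhere within $\delta$ of $V^*$. That Hamiltonian has a gap at $E$, so the box is $c\ell$-good by the Combes--Thomas bound. For $|d|>\ell/2$ the box is separated. There are only $O(\ell^4)$ such boxes, so it is likely that all are $c\ell$-good. Let $A_j$ be the maximum of $|\Psi|$ on the square $\mathcal N_j=[b_j-w,b_j+w]^2$. Then $|\Psi|\le e^{-c\ell}A_j$ on the $j$th cross section.

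Let $D_j$ be the part of $S$ strictly between the cross sections $j-1$ and $j+1$. It is likely that all $\|G_{D_j}\|\le L^3$. By Eqs.\ (\ref{eq-wegner}) and (\ref{eq-f}) we have $\EE\langle\br|f(H_{D_j})|\br\rangle\le C\ell$. There are $O(\ell^6)$ pairs $(j,\br)$ with $\br\in D_j\cap(\mathcal N_{j-1}\cup\mathcal N_j\cup\mathcal N_{j+1})$, so it is likely that this matrix element is at most $\ell^8$ for all of them. The Cauchy--Schwarz inequality then gives $|G_{D_j}(\br,\br')|\le\ell^8$ between such sites.

Equations (\ref{eq-poisson}) and (\ref{eq-off}) now yield
\begin{equation}
A_j\le C\ell^{10}e^{-c\ell}\max(A_{j-1},A_{j+1})+e^{-c\ell^2}
\end{equation}
for all barriers within $L/2$ of $\br_0$. For large $\ell$ the prefactor is below $1/2$. Iterating $\ell^2$ times gives $A_j\le e^{-c\ell^2}$ for the barriers within $6R$ of $\br_0$. One more application of Eq.\ (\ref{eq-poisson}), in a set $D_j$ containing $\br_0$, proves Eq.\ (\ref{eq-goal}).

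Thus $\lambda_2$ is finite. The same $V^*$ and $\ell$ serve for all energies within $\delta$ of $E$. Section \ref{sec-eig} therefore applies near every energy, which completes the proof of (ii).

\section{Application of the block-scaling picture to dilute impurities}
\label{sec-bsp}

One might suspect that the RMM and the BSP fail for the Lloyd model only because its blocks have unusual matrix elements. Result (iii) shows that they can fail even when the blocks are those of the standard model. To each box-distributed $V_x$ we independently add $K=W^{-C_1}$ with probability $p=W^2/\ln^2W$. We may still take $\rho=1/W$ and $\beta=cW^2$.

We first compute $\lambda_1$ from $1/\lambda_1=\lim n^{-1}\EE\ln|\det h_{[1,n]}|$. If a site $x$ splits an interval $I$ into $I'$ and $I''$, then
\[
\det h_I=\det h_{I'}\,\det h_{I''}\,(V_x-g'-g''),
\]
where $g'$ and $g''$ are the Green functions at the adjacent ends. They are independent of $V_x$, and each exceeds $t$ in modulus with probability at most $2\rho/t$. For given impurity positions, the mean logarithm of the modulus of the last factor is therefore $O(|\ln W|)$.

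Without impurities, $\EE\ln|\det h_{[1,n-1]}|$ is thus additive in $n$ up to this error, and it equals $n/\lambda_1^{\rm box}+O(|\ln W|)$. Cutting the chain at every impurity gives
\begin{equation}
\big|1/\lambda_1-1/\lambda_1^{\rm box}\big|\le Cp|\ln W|=CW^2/|\ln W| .
\end{equation}
Since $\lambda_1^{\rm box}\approx105/W^2$ \cite{KW81}, we have $\lambda_1/\lambda_1^{\rm box}\to1$.

Any fixed number of blocks of size $\lambda_1$ is free of impurities with probability $1-O(1/\ln^2W)$. The joint distribution of their levels and of all matrix elements $u$ hence differs from that of the pure box model by $O(1/\ln^2W)$ in total variation. The RMM and the BSP receive the same input for both models and predict Eq.\ (\ref{eq-she}) for both.

To bound the true $\lambda_2$, take $L=\lceil C/p\rceil$ and $a=C_0\ln(\rho L)$. We divide $[-3L,3L]$ into 24 equal intervals. For large $C$ each contains an impurity, except with total probability $q_0/2$. By Eq.\ (\ref{eq-wegner}), all rectangles in $[-3L,3L]^2$ have $\|G\|\le\rho L^7$, except with probability $O(1/L)$.

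Let $\Psi$ be a solution in $\Lambda_L(\br_0)$ with $|\br_0|\le2L$ and $|\Psi|\le1$. Where a particle sits on an impurity, the Schr\"odinger equation gives $|\Psi|\le8/K$ for small $W$. The site $\br_0$ either lies on such a line or is enclosed by four of them inside the box. Equation (\ref{eq-poisson}) then gives $|\Psi(\br_0)|\le C\rho L^8/K$, which is below $e^{-a}$ if $C_1$ is large. Finally, $\beta L\ge c\ln^2W\gg a$. The criterion (\ref{eq-crit}) is satisfied, and
\begin{equation}
\lambda_2\le2L/a\le C\lambda_1\ln\lambda_1 .
\end{equation}
The enhancement is at most logarithmic, although the BSP predicts a factor $U^2\lambda_1$.

\section{Conclusions}
\label{sec-concl}

We have shown that two particles with onsite interaction in a random chain are localized at every strength of disorder and interaction. We have also given two weakly disordered TIP models for which Eq.\ (\ref{eq-she}) overestimates $\lambda_2$ by a power of $\lambda_1$. Unlike the toy models of Ref.\ \cite{RSV01}, both have the Hubbard interaction, the correlated potential and the exchange symmetry of the TIP problem. This symmetry is therefore not enough to make the RMM or the BSP quantitatively correct.

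The results also give a partial answer to the question of when these arguments apply. By Sec.\ \ref{sec-bsp}, the typical properties of blocks of size $\lambda_1$ cannot by themselves imply any power-law enhancement. A derivation of Eq.\ (\ref{eq-she}) must also control the rare blocks that act as barriers.

All our bounds are upper bounds. They do not exclude an enhancement, and we have not shown that the exponent $3/2$ is attained. For pure box disorder the proof gives no explicit dependence of $\lambda_2$ on $\lambda_1$, so it is compatible with the data of Refs.\ \cite{Fra16,TAEF19}. That dependence remains open, as does the extension to more than two particles.

\end{document}
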